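\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\bd}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Critical domains of the heat content,\\ through the resolvent and the wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof of a theorem of Savo. For a smooth bounded domain in an analytic Riemannian manifold, it says that four conditions are equivalent: being critical for the heat content at all times, being critical for all exit time moments, having the constant flow property, and being an isoparametric tube over a minimal submanifold. The first three are linked by a single Hadamard formula for the resolvent. For the fourth, we deduce from Holmgren's theorem that a projection which commutes with the Laplacian also commutes with functions of the distance to the boundary. No heat asymptotics are needed. With Tataru's theorem in place of Holmgren's, the same proof removes the analyticity assumption.
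\end{abstract}

\noindent{\it AMS classification}: 58J35, 35N25, 53C40, 49Q10

\section{Introduction and main results}

This paper is about the domains of a Riemannian manifold whose heat content is stationary, at every time, under deformations that keep the volume fixed. Savo classified them in \cite{S3} when the metric is analytic. Our aim is to prove his theorem, including the parts that he takes from earlier papers, by a much shorter route.

Throughout, $M$ is a complete smooth Riemannian manifold of dimension $n$, and $\Omega\subset M$ is a bounded domain with smooth, nonempty boundary.

\begin{thm}\label{main}
The following conditions on $\Omega$ are equivalent.
\begin{itemize}
\item[a)] For each $t>0$, it is a critical domain of the heat content $H(t)$.
\item[b)] For each $k\geq 1$, it is a critical domain of the exit time moment $T_k$.
\item[c)] It has the constant flow property.
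\item[d)] It is an isoparametric tube around a closed minimal submanifold.
\end{itemize}
\end{thm}

This is the main theorem of \cite{S3}, except that d) is included there only for analytic $M$. The same restriction appears in the recent paper \cite{CP}. To our knowledge the smooth case is new.

The existing proof has two parts. In \cite{S3}, the first variation of $H(t)$ is computed from the differentiability of the heat kernel, a regularization of the initial data, Berger's formula for the variation of the Laplacian and a Rellich identity. The moments need a second variation formula, due to McDonald \cite{McD}. The equivalence of c) and d) is then quoted from \cite{S2}, which builds on \cite{S1}. That part rests on the complete small time expansion of the heat flow, on Hankel determinant identities which show that certain of its coefficients are nonzero, on the analytic regularity of free boundaries, and on a theorem of Ge and Tang \cite{GT}.

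We use none of these results. Apart from basic elliptic theory and Riemannian geometry, we need only the two general facts about waves stated in Section \ref{waves}. In the analytic case both are classical.

We now fix the definitions and describe the tools. The proofs begin in Section \ref{secvar}.

\subsection{The heat content and the constant flow property}

Let $\Delta=-\mathrm{div}\,\nabla$, and let $N$ be the inner unit normal of $\bd\Omega$. Integrals are taken with respect to the Riemannian measures, and $\norm{\cdot}$ is the norm of $L^2(\Omega)$. As an operator on $L^2(\Omega)$, $\Delta$ has the Dirichlet domain $\D=H^2\cap H^1_0$. The map $\bd_N:\D\to L^2(\bd\Omega)$ is continuous.

The temperature $u_t=e^{-t\Delta}1$ solves the heat equation with initial value $1$ and boundary value $0$. The {\it heat content} is
$$
H(t)=\int_\Omega u_t .
$$
The {\it constant flow property} means that, for each $t>0$, the function $\bd_Nu_t$ is constant on $\bd\Omega$.

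\subsection{Isoparametric tubes}

\begin{defi}\label{tube}
Let $P\subset\Omega$ be a closed embedded submanifold, and let $d$ be the distance to $P$. We call $\Omega$ a {\rm smooth tube} of radius $L$ around $P$ if $\bar\Omega=\{d\leq L\}$, $\bd\Omega=\{d=L\}$, and $d$ is smooth on $\bar\Omega\setminus P$. The tube is {\rm isoparametric} if, for $0<s\leq L$, the mean curvature $\Delta d$ of the hypersurface $\{d=s\}$ is constant.
\end{defi}

Smoothness of the equidistants is understood here as in \cite[Section 2.1]{S2}: the tube contains no cut point of $P$.

\subsection{Exit time moments}

The exit time functions are given by $E_0=1$ and $\Delta E_k=kE_{k-1}$, with $E_k=0$ on $\bd\Omega$ for $k\geq1$. Equivalently, $E_k=k!\,\Delta^{-k}1$. The {\it exit time moments} are
$$
T_k=\int_\Omega E_k,\qquad k\geq 1 .
$$
We write $E$ for the torsion function $E_1$.

\subsection{Deformations and critical domains}

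A deformation is a smooth family of embeddings $f_\eps:\bar\Omega\to M$ which starts at the inclusion, for instance $f_\eps(x)=\exp_x(\eps V(x))$. We put $\Omega_\eps=f_\eps(\Omega)$, denote the initial velocity by $V$, and use a dot for $d/d\eps$ at $\eps=0$. As in \cite{S3}, $\Omega$ is {\it critical} for a functional $\mathcal F$ if $\dot{\mathcal F}=0$ whenever
\begin{equation}\label{vp}
\int_{\bd\Omega}\scal VN=0 .
\end{equation}
One gets the same notion by asking that $\abs{\Omega_\eps}$ be exactly constant. Indeed, the first variations below depend only on $\scal VN$, and under \eqref{vp} the volume can be restored by a normal displacement of order $\eps^2$.

\subsection{First variation of the resolvent}

Write $1=\sum_\lambda\phi_\lambda$, where $\lambda$ runs over the distinct Dirichlet eigenvalues and $\phi_\lambda$ is the orthogonal projection of $1$ onto the eigenspace of $\lambda$. For complex $z$ outside the spectrum set
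$$
w_z=(\Delta-z)^{-1}1,\qquad F(z)=\int_\Omega w_z .
$$
With convergence in $\D$, we have
\begin{equation}\label{series}
u_t=\sum_\lambda e^{-\lambda t}\phi_\lambda,\qquad
w_z=\sum_\lambda\frac{\phi_\lambda}{\lambda-z},\qquad
E_k=k!\sum_\lambda\frac{\phi_\lambda}{\lambda^k}\quad(k\geq1).
\end{equation}
The numbers $\int_\Omega\phi_\lambda=\norm{\phi_\lambda}^2$ have finite sum $\abs\Omega$, so the following identities can be checked term by term:
\begin{equation}\label{three}
\begin{gathered}
T_k=k\,F^{(k-1)}(0),\qquad
H(t)=\frac1{2\pi i}\int_\Gamma e^{-tz}F(z)\,dz,\\
F(z)=\int_0^\infty e^{tz}H(t)\,dt\quad(z<0).
\end{gathered}
\end{equation}
Here $\Gamma$ consists of the two rays $\arg z=\pm\pi/4$ and is oriented upwards.

Given a deformation, choose $c>0$ such that the spectrum of $\Omega_\eps$ lies in $[c,\infty)$ for all small $\eps$. Put $Z={\bf C}\setminus[c,\infty)$.

\begin{thm}\label{var}
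The first variation $\dot F$ is holomorphic on $Z$, and
\begin{equation}\label{hadamard}
\dot F(z)=-\int_{\bd\Omega}\scal VN\,(\bd_Nw_z)^2 .
\end{equation}
The first variations $\dot T_k$ and $\dot H(t)$ exist, and \eqref{three} remains true with $\dot T_k,\dot H,\dot F$ in place of $T_k,H,F$.
\end{thm}

\subsection{Two facts about waves}\label{waves}

\noindent{\bf Finite propagation speed} (see \cite[Chapter 2]{Tay}). {\it If $f\in C_c^\infty(\Omega)$, then $\cos(t\sqrt\Delta)f$ is supported within distance $\abs t$ of the support of $f$.}

\medskip

\noindent{\bf Unique continuation.} {\it Let $v$ and $\Psi$ be smooth real functions near a point $q\in{\bf R}\times M$, with $\bd_t^2v+\Delta v=0$. Assume that $\abs{\bd_t\Psi}<\abs{\nabla\Psi}$ at $q$, where $\nabla$ is the gradient on $M$. If $v$ vanishes where $\Psi<\Psi(q)$, then $v$ vanishes near $q$.}

\medskip

The assumption on $\Psi$ makes its level set non-characteristic. For analytic $M$, the second statement is therefore a case of Holmgren's theorem \cite[Theorem 5.3.1]{Ho}, which does not require $\Psi$ to be analytic. This is enough for the theorem as stated in \cite{S3}. For smooth $M$ the statement is a theorem of Tataru \cite{Tat}; see \cite{LL} for an exposition. We apply it once, in Lemma \ref{commute}.

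\subsection{Remarks}

Several ingredients of the proof have earlier sources.

Laplace transforms in time occur in \cite{S3}, and for other overdetermined heat problems in \cite{MS}. In fact \eqref{hadamard} is the Laplace transform of the variation formula of \cite{S3}; the saving comes from transforming before differentiating. Its proof is the classical Hadamard computation. Differentiating a semigroup through a contour integral is also standard \cite[Chapter IX]{Ka}. The passage from the heat flow to the functions $\phi_\lambda$ appears in \cite[Theorem 11]{S1} and in \cite{CP}.

The use of finite speed together with unique continuation to recognize the functions supported in a collar comes from control theory and Belishev's boundary control method \cite{Be,BD}. The operator $X$ of Lemma \ref{radial} is the transport operator of geometric optics, and it also enters the recursion used in \cite{S1}. The new step is to apply these tools to the projection $\Pi$ of Section \ref{secproj}.

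The implication from d) to c) is due to Shklover \cite{Shk} for spherical domains with connected boundary. In general it is proved in \cite{S2} by averaging, and we give a variational form of that argument. In Section \ref{end}, the idea of studying the torsion function and the rank of the focal map follows \cite{S2} and Wang \cite{Wa}. Minimality of focal submanifolds is the theorem of \cite{GT}. We prove what we need of all these results.

\subsection{Scheme of proof}

Section \ref{secvar} proves Theorem \ref{var}, and Section \ref{secabc} deduces the equivalence of a), b) and c). Section \ref{seccd} shows that c) and d) are equivalent, which completes the proof of Theorem \ref{main}. The Appendix recalls the proofs of three standard facts about normal coordinates.

\section{Proof of the first variation formula}\label{secvar}

Pull the Laplacian of $\Omega_\eps$ back to an operator $\Delta_\eps$ on $\Omega$. For $z\in Z$ and every $j\geq0$, the map $\Delta_\eps-z:H^{j+2}\cap H^1_0\to H^j$ is an isomorphism. It is smooth in $(\eps,z)$ and holomorphic in $z$, hence so is its inverse. Thus the function $w_z^\eps$ associated with $\Omega_\eps$ is smooth in $(\eps,z,x)$ up to the boundary. Its integral $F_\eps(z)$ is smooth in $(\eps,z)$ and holomorphic in $z$. In particular $\dot F$ is holomorphic, and the first identity in \eqref{three} can be differentiated.

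Fix $z$, write $w=w_z$, and let $\dot w$ be the derivative of $w^\eps_z$ at a fixed point of $M$. Differentiating $(\Delta-z)w_z^\eps=1$ and the boundary condition $w_z^\eps(f_\eps(y))=0$ gives
$$
(\Delta-z)\dot w=0\quad\text{in }\Omega,\qquad
\dot w=-\scal VN\,\bd_Nw\quad\text{on }\bd\Omega .
$$
Since $w=0$ on $\bd\Omega$, the motion of the boundary contributes no term to $\dot F$. Green's formula then gives
$$
\dot F(z)=\int_\Omega\dot w=\int_\Omega\dot w\,(\Delta-z)w=\int_{\bd\Omega}\dot w\,\bd_Nw,
$$
which is \eqref{hadamard}.

It remains to justify differentiation under the two integrals in \eqref{three}. For $z\in\Gamma\setminus\{0\}$ and $\lambda>0$ we have $\sqrt2\,\abs{\lambda-z}\geq\max(\lambda,\abs z)$. Hence, by \eqref{series},
$$
\norm{\Delta w_z}\leq C,\qquad \norm{w_z}\leq C\abs z^{-1},\qquad
\norm{\nabla w_z}^2\leq\norm{w_z}\,\norm{\Delta w_z}\leq C\abs z^{-1}.
$$
The trace inequality $\int_{\bd\Omega}\abs h^2\leq C\norm h\,\norm h_{H^1}$ and the $H^2$ estimate yield
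$$
\int_{\bd\Omega}\abs{\nabla w_z}^2\leq C\norm{\nabla w_z}\,\norm{\Delta w_z}\leq C\abs z^{-1/2}.
$$
The same bounds hold on $\Omega_\eps$, uniformly for small $\eps$, because the pulled back metrics depend smoothly on $\eps$. Applying \eqref{hadamard} at $\Omega_\eps$, we get
$$
\abs{\bd_\eps F_\eps(z)}\leq C\abs z^{-1/2}\quad\text{on }\Gamma .
$$
By dominated convergence, the second identity in \eqref{three} can be differentiated. It shows that the heat content $H_\eps$ of $\Omega_\eps$ satisfies
$$
\abs{\bd_\eps H_\eps(t)}\leq C\int_0^\infty e^{-ts/\sqrt2}s^{-1/2}\,ds\leq Ct^{-1/2}.
$$
This bound allows us to differentiate the third identity as well. \qed

\section{Equivalence between parts a), b) and c) of Theorem \ref{main}}\label{secabc}

\begin{lemma}\label{spectral}
The constant flow property is equivalent to each of the following:
\begin{itemize}
\item[i)] $\bd_N\phi_\lambda$ is constant on $\bd\Omega$ for every $\lambda$;
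\item[ii)] $\bd_Nw_z$ is constant on $\bd\Omega$ for every $z<0$.
\end{itemize}
\end{lemma}

\begin{proof}
A function on $\bd\Omega$ is constant exactly when it is orthogonal to every smooth $\beta$ of mean zero. Fix such a $\beta$ and put $c_\lambda=\int_{\bd\Omega}\beta\,\bd_N\phi_\lambda$. By \eqref{series},
$$
\int_{\bd\Omega}\beta\,\bd_Nu_t=\sum_\lambda c_\lambda e^{-\lambda t},\qquad
\int_{\bd\Omega}\beta\,\bd_Nw_z=\sum_\lambda\frac{c_\lambda}{\lambda-z}.
$$
If all the $c_\lambda$ vanish, so do both sums. Otherwise the first nonzero term dominates the first sum as $t\to\infty$. It also gives a pole of the second sum, which is meromorphic and so cannot vanish for all $z<0$.
\end{proof}

Fix a deformation. By Theorem \ref{var} and the identity theorem on the connected set $Z$,
$$
\dot H(t)=0\ \text{ for all }t>0
\iff \dot F(z)=0\ \text{ for all }z<0
\iff \dot T_k=0\ \text{ for all }k .
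$$
Thus a) and b) both say that $\Omega$ is critical for $F(z)$, for every $z<0$. By \eqref{hadamard}, this means that $(\bd_Nw_z)^2$ is constant on $\bd\Omega$ for every $z<0$. For such $z$ the maximum principle gives $w_z\geq0$, and hence $\bd_Nw_z\geq0$. The square can therefore be dropped, and by Lemma \ref{spectral} the resulting condition is c). \qed

\section{Equivalence between parts c) and d) of Theorem \ref{main}}\label{seccd}

\subsection{Normal coordinates}

Let $\rho$ be the signed distance to $\bd\Omega$, positive in $\Omega$. For $y\in\bd\Omega$ put
$$
\Phi(r,y)=\gamma_y(r)=\exp_y(rN(y)).
$$
Let $R>0$ be the largest number such that $\Phi$ maps $[0,R)\times\bd\Omega$ diffeomorphically onto the collar $U=\{0\leq\rho<R\}$, with $\rho(\Phi(r,y))=r$. We use $(r,y)$ as coordinates on $U$, and call a function {\it radial} if it depends only on $r$.

The volume element of $U$ is $\theta(r,y)\,dr\,dy$. The Jacobian $\theta$ is smooth up to $r=R$, and
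\begin{equation}\label{theta}
\theta(0,y)=1,\qquad \Delta\rho=-\frac{\bd_r\theta}{\theta}\quad\text{on }U .
\end{equation}
Write $\Phi_R=\Phi(R,\cdot)$. The following standard facts are proved in the Appendix.

\begin{lemma}\label{standard}
\begin{itemize}
\item[i)] Either $\theta(R,\cdot)$ has a zero, or $\Phi_R$ is not injective.
\item[ii)] The order of vanishing of $\theta(\cdot,y)$ at $R$ equals $\dim\ker d_y\Phi_R$.
\item[iii)] Let $d$ be the distance to a closed submanifold of codimension $m+1$. If $\xi$ is a unit normal vector and $A_\xi$ is its shape operator, then
$$
\Delta d(\exp s\xi)=-\frac ms+\mathrm{tr}A_\xi+O(s)\quad\text{as }s\to0^+ .
$$
\end{itemize}
\end{lemma}

\subsection{Proof that d) implies c)}

On a smooth tube of radius $L$, the integral curves of $-\nabla d$ are geodesics of length $L$ which leave $\bd\Omega$ orthogonally and end on $P$. Hence $\rho=L-d$, $R=L$ and $U=\bar\Omega\setminus P$. If the tube is isoparametric, then $\theta$ is radial by \eqref{theta}.

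For $z<0$, the function $w_z$ is the unique minimizer in $H^1_0(\Omega)$ of
$$
\int_\Omega\abs{\nabla f}^2+\abs z\int_\Omega f^2-2\int_\Omega f .
$$
Let $\bar w(r)$ be the mean of $w_z(\Phi(r,\cdot))$ over $\bd\Omega$. It is smooth on $[0,R]$ and vanishes at $0$, so $\bar w\circ\rho$ is Lipschitz and lies in $H^1_0(\Omega)$. Since $\theta$ is radial, replacing $w_z$ by $\bar w\circ\rho$ preserves the last integral. By the Cauchy--Schwarz inequality it does not increase the other two. Therefore $w_z=\bar w\circ\rho$, and $\bd_Nw_z=\bar w'(0)$ is constant. Lemma \ref{spectral} gives c). \qed

\subsection{A projection which commutes with the distance}\label{secproj}

For the rest of the section we assume c). Let $K\subset L^2(\Omega)$ be the closed span of the $\phi_\lambda$, and let $\Pi$ be the orthogonal projection onto $K$. Both $1$ and $E$ belong to $K$. Since $\Pi$ preserves each eigenspace, it preserves $\D$ and commutes with $\Delta$ and with all functions of $\Delta$.

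On normal derivatives, $\Pi$ acts by averaging:
\begin{equation}\label{mean}
\bd_N(\Pi f)=\frac1{\abs{\bd\Omega}}\int_{\bd\Omega}\bd_Nf\qquad\text{for all }f\in\D .
\end{equation}
Indeed, the expansion of $\Pi f$ in the $\phi_\lambda$ converges in $\D$, so $\bd_N(\Pi f)$ is constant by Lemma \ref{spectral}. The constant is found from Green's formula and $\Pi1=1$:
$$
\int_{\bd\Omega}\bd_N(\Pi f)=\int_\Omega\Pi\Delta f=\int_\Omega\Delta f=\int_{\bd\Omega}\bd_Nf .
$$

We identify $\psi\in C_c^\infty([0,R))$ with the function on $\bar\Omega$ which equals $\psi\circ\rho$ on $U$ and $0$ elsewhere.

\begin{lemma}\label{commute}
The projection $\Pi$ commutes with multiplication by every $\psi\in C_c^\infty([0,R))$.
\end{lemma}

\begin{proof}
Fix $\tau\in(0,R)$ and $f\in C_c^\infty(\{\rho>\tau\})$. We first show that $\Pi f=0$ on $\{0\leq\rho<\tau\}$. Consider the wave
$$
v(t,\cdot)=\cos(t\sqrt\Delta)\,\Pi f=\Pi\cos(t\sqrt\Delta)f .
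$$
It is smooth on ${\bf R}\times\bar\Omega$, because $\Pi f$ lies in the domain of every power of $\Delta$. For $\abs t<\tau$, finite propagation speed shows that $\cos(t\sqrt\Delta)f$ vanishes near $\bd\Omega$. By \eqref{mean},
$$
v=\bd_Nv=0\quad\text{on }(-\tau,\tau)\times\bd\Omega .
$$
The wave equation expresses $\bd_r^2v$ through derivatives of lower order in $r$, so all derivatives of $v$ vanish there. Extending by zero, we regard $v$ as a smooth solution on $(-\tau,\tau)\times M$.

Suppose that $v(0,x_0)\neq0$ at a point with $\rho(x_0)<\tau$. Choose $\delta>0$ with $\rho(x_0)+\delta<\tau$, and put
$$
\Psi(t,x)=\rho(x)+\sqrt{t^2+\delta^2}.
$$
On the support of $v$ we have $\rho\geq0$, and hence $\abs t\leq\Psi$. Since $\Psi(0,x_0)<\tau$, the part of the support where $\Psi\leq\Psi(0,x_0)$ is compact. So the restriction of $\Psi$ to the support attains its minimum at some point $q$. At $q$ we have $0\leq\rho<R$. Thus $\Psi$ is smooth near $q$, with $\abs{\bd_t\Psi}<1=\abs{\nabla\Psi}$. As $v$ vanishes where $\Psi<\Psi(q)$, unique continuation shows that $q$ is not in the support, a contradiction.

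By density, $\Pi$ preserves $L^2(\{\rho>\tau\})$. Being self-adjoint, it commutes with the orthogonal projection onto this subspace, which is multiplication by the indicator function $\chi_\tau$ of $\{\rho>\tau\}$. The lemma follows, since on $\Omega$
$$
\psi=\psi(0)+\int_0^R\psi'(\tau)\,\chi_\tau\,d\tau .
$$
\end{proof}

\subsection{The density and the torsion function are radial}

\begin{lemma}\label{radial}
The functions $\theta$ and $E$ are radial on $U$.
\end{lemma}

\begin{proof}
By \eqref{theta} and the product rule, for $f\in\D$ and $\psi\in C_c^\infty((0,R))$ we have
\begin{equation}\label{product}
\Delta(\psi f)-\psi\Delta f+\psi''f=-\psi'\,Xf,\qquad
Xf=2\theta^{-1/2}\,\bd_r(\theta^{1/2}f).
\end{equation}
By Lemma \ref{commute}, the operator on the left commutes with $\Pi$. Hence so does $\psi'X$.

Let $\beta\in C^\infty(\bd\Omega)$ have mean zero. Define $a=\beta(y)\theta^{-1/2}$ on $U$, and $a=0$ elsewhere. Then $\norm a^2=R\int_{\bd\Omega}\beta^2$ is finite, and $Xa=0$ on $U$. We claim that $b=\Pi a$ vanishes on $U$.

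Given $\psi\in C_c^\infty((0,R))$, choose $\zeta\in C_c^\infty((0,R))$ equal to $1$ near the support of $\psi$. Then $\zeta a\in\D$, so $\zeta b=\Pi(\zeta a)\in\D$, and
$$
\psi'Xb=\psi'X\,\Pi(\zeta a)=\Pi\big(\psi'X(\zeta a)\big)=0 .
$$
As $\psi$ is arbitrary, $b$ is locally in $H^2$ and satisfies $Xb=0$ for $0<r<R$. This means that $b=\tilde\beta(y)\theta^{-1/2}$ on $U$, for some $\tilde\beta\in H^2(\bd\Omega)$.

Now take $\eta\in C_c^\infty([0,R))$ with $\eta(r)=r$ near $0$. The function $\eta a\in\D$ has normal derivative $\beta$, and $\Pi(\eta a)=\eta b$ has normal derivative $\tilde\beta$. By \eqref{mean}, $\tilde\beta$ is the mean of $\beta$, which is zero. This proves the claim.

Consequently $\Pi(\psi a)=\psi b=0$ for all $\psi\in C_c^\infty((0,R))$. So for every smooth $h\in K$,
$$
0=\int_\Omega\psi\,a\,h=\int_0^R\psi(r)\Big(\int_{\bd\Omega}\beta\,\theta^{1/2}h\,dy\Big)dr .
$$
Since $\psi$ and $\beta$ are arbitrary, $\theta^{1/2}h$ is radial. It remains to take $h=1$, and then $h=E$.
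\end{proof}

\subsection{Proof that c) implies d)}\label{end}

By Lemma \ref{radial} and continuity, we can write $\theta=\theta(r)$ and $E(\gamma_y(r))=e(r)$, with $\theta$ and $e$ smooth on $[0,R]$. Moreover,
\begin{equation}\label{grad}
\nabla E(\gamma_y(r))=e'(r)\,\gamma_y'(r)\qquad(0\leq r\leq R).
\end{equation}

\noindent{\bf Step 1.} {\it The collar is dense in $\bar\Omega$.} Integrating $\Delta E=1$ over $\{\rho>r\}$ gives
\begin{equation}\label{flux}
\abs{\{\rho>r\}}=\abs{\bd\Omega}\,\theta(r)\,e'(r)\qquad(0\leq r<R).
\end{equation}
By Lemma \ref{standard} i), either $\theta(R)=0$ or two distinct geodesics $\gamma_y$ meet at time $R$. In the second case their velocities at that time differ, and \eqref{grad} forces $e'(R)=0$. In both cases, letting $r\to R$ in \eqref{flux} shows that $\{\rho\geq R\}$ has measure zero. Hence $U$ is dense, and $\bar\Omega=\Phi([0,R]\times\bd\Omega)$ by compactness.

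Define the compact set
$$
P=\Phi_R(\bd\Omega)=\{\rho=R\}=\bar\Omega\setminus P .
$$
The distance to $P$ is $d=R-\rho$. Indeed, $d\geq R-\rho$ because $\rho$ is $1$-Lipschitz, and the reverse inequality follows by moving along the normal geodesic through a nearest boundary point. So $\bar\Omega=\{d\leq R\}$ and $\bd\Omega=\{d=R\}$. On $\bar\Omega\setminus P$, the function $d$ is smooth and $\Delta d=\theta'/\theta$ is radial. It only remains to prove that $P$ is a minimal submanifold.

\medskip

\noindent{\bf Step 2.} {\it $P$ is an embedded submanifold.} Let $m\geq0$ be the order of vanishing of $\theta$ at $R$. By Lemma \ref{standard} ii), $\Phi_R$ has constant rank $n-1-m$. By \eqref{flux} and Step 1,
$$
e'(r)=\frac1{\theta(r)}\int_r^R\theta\ \sim\ \frac{R-r}{m+1}\quad\text{as }r\to R .
$$
Thus $e'(R)=0$ and $e''(R)\neq0$. In particular, $\nabla E=0$ on $P$.

Fix $p\in P$. The fibre $Y=\Phi_R^{-1}(p)$ is a nonempty manifold of dimension $m$. For $y\in Y$, differentiating \eqref{grad} shows that $\gamma_y'(R)$ is an eigenvector of the Hessian of $E$ at $p$, with eigenvalue $e''(R)$. The map $y\mapsto\gamma'_y(R)$ is a continuous injection of $Y$ into the unit sphere of this eigenspace. By invariance of domain, the eigenspace has dimension at least $m+1$.

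The Hessian at $p$ therefore has rank at least $m+1$. In local coordinates, we can choose $m+1$ partial derivatives $\bd_iE$ whose differentials at $p$ are independent. Near $p$, their common zero set is a submanifold $S$ of dimension $n-1-m$ which contains $P$. Near a point of $Y$, the map $\Phi_R$ takes values in $S$ and has rank $\dim S$, so its image contains a neighborhood of $p$ in $S$. Hence $P=S$ near $p$.

\medskip

\noindent{\bf Step 3.} {\it $P$ is minimal.} Let $\xi$ be a unit normal vector of $P$. Since $\Delta d$ is radial, it takes the same value at $\exp(s\xi)$ and $\exp(-s\xi)$ for small $s>0$. Lemma \ref{standard} iii) gives $\mathrm{tr}A_\xi=\mathrm{tr}A_{-\xi}=-\mathrm{tr}A_\xi$, so $\mathrm{tr}A_\xi=0$. This proves d), and with it Theorem \ref{main}. \qed

\section{Appendix: proof of Lemma \ref{standard}}

i) Suppose that both alternatives fail. Since $\rho\circ\Phi=r$, the map $\Phi$ is then an injective immersion on the compact set $[0,R]\times\bd\Omega$. It remains one, with values in $\bar\Omega$, on $[0,R']\times\bd\Omega$ for some $R'>R$. Every $x\in\bar\Omega$ equals $\Phi(\rho(x),y)$ for a nearest boundary point $y$, and $\rho\circ\Phi\leq r$ always holds. Hence $\Phi$ maps $[0,R')\times\bd\Omega$ onto $\{0\leq\rho<R'\}$, and $\rho\circ\Phi=r$ there by injectivity. This contradicts the maximality of $R$.

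\medskip

\noindent ii) In a parallel orthonormal frame normal to $\gamma_y$, we have $\theta=\det J$, where $J(r)=d_y\Phi(r,\cdot)$ is a matrix of Jacobi fields and $J^TJ'$ is symmetric. By this symmetry, $J'(R)$ maps $\ker J(R)$ into the orthogonal complement of the image of $J(R)$. It does so injectively, because a nonzero Jacobi field cannot vanish together with its derivative. In a basis adapted to $\ker J(R)$ we get $\det J(r)\sim c\,(r-R)^m$, with $c\neq0$ and $m=\dim\ker J(R)$.

\medskip

\noindent iii) The Jacobian of $(s,\xi)\mapsto\exp(s\xi)$ is the determinant of $n-1$ Jacobi fields. In a parallel frame, $m$ of them have the form $s\,e_i+O(s^3)$, with $e_i$ normal to the submanifold and to $\xi$. The others have the form $e_j-sA_\xi e_j+O(s^2)$, with $e_j$ tangent. The Jacobian is thus $s^m$ times a smooth function of the form $1-s\,\mathrm{tr}A_\xi+O(s^2)$. Its logarithmic derivative in $s$ is $-\Delta d$. \qed

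\end{document}
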